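\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\setlist{topsep=.3em,itemsep=.1em}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathcal S}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Sep}{\operatorname{Sep}}
\newcommand{\Red}{\operatorname{Red}}
\newcommand{\Unif}{\operatorname{Unif}}
\newcommand{\Code}{\operatorname{Code}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\pred}{\operatorname{pred}}
\newcommand{\Lv}{\operatorname{Lv}}
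\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\ext}{\trianglelefteq}
\newcommand{\pa}[1]{\langle #1\rangle}
\newcommand{\bS}[1]{\boldsymbol{\Sigma}^1_{#1}}
\newcommand{\bP}[1]{\boldsymbol{\Pi}^1_{#1}}
\newcommand{\bD}[1]{\boldsymbol{\Delta}^1_{#1}}
\newcommand{\tS}{\mathsf{\Sigma}}
\newcommand{\tP}{\mathsf{\Pi}}
\newcommand{\tsep}{\mathsf{sep}}
\newcommand{\tboth}{\mathsf{both}}
\newcommand{\tnone}{\mathsf{none}}

\title{Patterns of separation, reduction and uniformization\\ in forcing extensions of $L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which boldface separation, reduction and uniformization properties can hold together at the projective levels $n\ge3$. Besides the classical restrictions there is exactly one more: in $\ZFC$, $\Pi^1_n$-reduction refutes $\Sigma^1_{n+1}$-separation. Every constructible set of such properties which respects these restrictions holds in a ccc extension of $L$ satisfying $\CH$. In particular, the whole uniformization pattern of projective determinacy can be forced over $L$. Moreover, separation can be made to hold or to fail for each of the classes $\bS n$ and $\bP n$, $n\ge3$, independently.
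\end{abstract}

\section{Introduction}

Let $\R=2^\omega$, and let $\Gamma$ be a projective pointclass with dual $\check\Gamma$. We write $\Sep(\Gamma)$ if disjoint sets in $\Gamma$ can always be separated by a set in $\Gamma\cap\check\Gamma$. We write $\Red(\Gamma)$ if any two sets in $\Gamma$ have disjoint subsets in $\Gamma$ with the same union, and $\Unif(\Gamma)$ if every relation in $\Gamma$ contains a function in $\Gamma$ with the same domain. Boldface symbols allow real parameters. The classical relations between these properties are
\begin{equation}\label{eq:classical}
\begin{gathered}
\Unif(\Gamma)\Rightarrow\Red(\Gamma)\Rightarrow\Sep(\check\Gamma),\qquad
\Red(\Gamma)\Rightarrow\neg\Sep(\Gamma),\\
\Unif(\Pi^1_n)\Rightarrow\Unif(\Sigma^1_{n+1}),
\end{gathered}
\end{equation}
and lightface uniformization implies its boldface form \cite[Chapter~4]{Mos}. Kond\^o's theorem settles the first two levels. Above them, $V=L$ gives uniformization for every $\Sigma^1_n$ \cite{Add}, while projective determinacy gives it for $\Pi^1_{2k+1}$ and $\Sigma^1_{2k+2}$ \cite[6C]{Mos}.

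The search for other patterns goes back to Harrington. As reported in \cite[footnote~1]{KL18}, Sami's thesis attributes to him, for each fixed $n\ge3$, models for all four combinations of $\Sep(\bS n)$ and $\Sep(\bP n)$, and a model in which both fail at all levels $n\geq 3$. We know of no published proof of the last claim, or of the claim that both can hold. Failure on both sides of one level was proved by Kanovei and Lyubetsky \cite{KL21}.

Hoffelner forced $\Sigma^1_3$-separation \cite{Hsep} and $\Pi^1_3$-uniformization \cite{Hup} over $L$, and combined the latter with $\Sigma^1_m$-uniformization for all $m\ge4$ \cite{Hmixed}. The strongest results so far are the two main theorems of \cite{H}. The first gives an extension of $L$ with $\Sep(\Sigma^1_n(a))$ for all $n\ge3$ and all reals $a$. The second gives, for each \emph{single} $n\ge3$, an extension with $\Unif(\Pi^1_n)$. It is left open there whether even $\Pi^1_3$- and $\Pi^1_5$-uniformization can be forced together over $L$.

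\subsection{Main results}

We show that the levels can be treated independently, subject to one restriction.

\begin{mainthm}\label{main:pattern}
Let $\tau\in L$ assign to each $n\ge3$ one of the five types $\tP,\tS,\tsep,\tboth,\tnone$, and suppose that $\tau(n)=\tP$ implies $\tau(n+1)=\tS$. Then in $L$ there is a ccc forcing of size $\aleph_1$ which forces $\CH$ and the following, for all $n\ge3$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\tau(n)=\tP$, then $\Unif(\Pi^1_n)$.
\item If $\tau(n)=\tS$, then $\Unif(\Sigma^1_n)$.
\item If $\tau(n)=\tsep$, then $\Sep(\Sigma^1_n(a))$ holds for every real $a$, and $\Sep(\bP n)$ fails.
\item If $\tau(n)=\tboth$, then $\Sep(\bS n)$ and $\Sep(\bP n)$ hold.
\item If $\tau(n)=\tnone$, then $\Sep(\bS n)$ and $\Sep(\bP n)$ fail.
\end{enumerate}
\end{mainthm}

The restriction on $\tau$ is necessary by \eqref{eq:classical}. Both main theorems of \cite{H} are special cases. Alternating $\tP$ and $\tS$ forces the uniformization pattern of projective determinacy, or its shift by one level. This answers both parts of \cite[Question~3]{H}. Taking $\tP,\tS$ at the levels $n,n+1$ and $\tsep$ elsewhere answers \cite[Question~4]{H}. The type $\tboth$ answers \cite[Question~5]{H} for the boldface classes; we do not obtain its lightface form.

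Questions~1 and~2 of \cite{H} ask whether $\Pi$-reduction can hold at two adjacent levels, or at all levels $n\geq 3$. It cannot.

\begin{mainthm}[$\ZFC$]\label{main:zfc}
Let $n\ge1$. If $\Red(\bP n)$ holds, then $\Sep(\bS{n+1})$ fails. If $\Red(\Pi^1_n)$ holds, then there are two disjoint $\Sigma^1_{n+1}$ sets which no $\bD{n+1}$ set separates. In either case the corresponding reduction property fails on the $\Pi$-side of level $n+1$.
\end{mainthm}

Together the two theorems show that there is no further obstruction.

\begin{mainthm}\label{main:class}
Let $\mathcal T\in L$ be a set of statements $\Sep(\Gamma)$, $\Red(\Gamma)$, $\Unif(\Gamma)$ about boldface projective classes of levels at least three, closed under $\Unif(\Gamma)\Rightarrow\Red(\Gamma)\Rightarrow\Sep(\check\Gamma)$. If $\mathcal T$ contains one of the pairs
\[
\{\Red(\Gamma),\Sep(\Gamma)\},\qquad\{\Red(\bP n),\Sep(\bS{n+1})\},
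\]
then $\ZFC$ refutes it. Otherwise $\mathcal T$ holds in a ccc extension of $L$ satisfying $\CH$.
\end{mainthm}

\subsection{The method}

Constructions at the third level use Shoenfield absoluteness, a $\Sigma^1_3$ predicate which can be made true of exactly the intended reals, and products. We axiomatize this situation at an arbitrary level $n$ and call it an \emph{$n$-system}. Each type is then an operation which turns an $n$-system into a system of higher level, all of whose models have the property wanted at level $n$, or acquire it in the next step. We pass to existentially closed models, as in Robinson's model-theoretic forcing. So the next step works with actual truth and never looks inside the earlier ones.

Several ideas are Hoffelner's. From \cite{H} we take certified and possible statements, separation rules which store the rules in force at their creation, the finite sets of indices, and the way in which a coding predicate is lifted by one level. From \cite{Hup,H} we take the thinning process for $\Pi$-uniformization, with its coherent choice functions, phases and newly added values. No result of these papers is assumed.

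There are two main new points. First, in \cite{Hup,H} the phases follow the time of the iteration. Here any two extensions share their phases, so that they can be amalgamated with preservation of $\Sigma^1_{n+1}$ truth. This is what allows the construction to continue at level $n+2$. Second, the hypothesis of an instance of $\bP n$-separation is a $\Pi^1_{n+1}$ statement, which is decided only by the next step. We hand such instances on by means of \emph{locks}.

\subsection{How to read this paper}

Section~\ref{sec:coding} contains the coding, and Section~\ref{sec:systems} defines systems. Sections~\ref{sec:sep} and~\ref{sec:up} carry out the operations and are independent of each other. Section~\ref{sec:iteration} proves Theorem~\ref{main:pattern}, and Section~\ref{sec:red} proves Theorems~\ref{main:zfc} and~\ref{main:class}. A reader who is not interested in the type $\tboth$ may assume that there are no locks.

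\subsection{Notation}

The cardinals $\omega_1$ and $\omega_2$ are always those of $L$. We use a recursive injective coding $\pa{\cdots}$ of finite tuples by reals, with recursive inverses, and regard natural numbers as reals. Reals which are to be coded are called \emph{words}. A statement \emph{over} $M$ is a projective statement with real parameters from $M$.

\section{Coding machinery}\label{sec:coding}

\subsection{The coding forcing}

We code against a definable sequence of Cohen reals, as Jensen and Solovay \cite{JS} and Harrington (see \cite{KL18}) do. Let $\mathcal X$ be the space of functions $2^{<\omega}\to\omega$. In $L$ define $\lambda_\alpha$ and $c_\alpha$ for $\alpha<\omega_1$ as follows. Let $\lambda_\alpha$ be the least $\lambda$ above $\alpha$ and above all earlier $\lambda_\beta$ such that $L_\lambda\models\ZFC^-$ and $(c_\beta)_{\beta<\alpha}\in L_\lambda$. Let $c_\alpha$ be the $<_L$-least element of $\mathcal X$ which is Cohen generic over $L_{\lambda_\alpha}$. The set of all $c_\alpha$ is $\Sigma^1_2$, so the following formula is $\Sigma^1_3$:
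\[
\Phi_3(w)\ \longleftrightarrow\ \exists r\in\omega^\omega\ \forall\alpha<\omega_1\ \forall^\infty k\ \ r(k)\ne c_\alpha(w\res k).
\]

\begin{lemma}\label{lem:luzin}
In $L$, let $\mathcal A$ be an uncountable family of pairwise disjoint $m$-element subsets of $\omega_1$. Then $\{(c_\beta)_{\beta\in a}:a\in\mathcal A\}$ is somewhere dense in $\mathcal X^m$.
\end{lemma}
\begin{proof}
Otherwise its closure is a nowhere dense set with a code in some $L_\gamma$, $\gamma<\omega_1$. Take $a\in\mathcal A$ with $\min a>\gamma$. By the product lemma, $(c_\beta)_{\beta\in a}$ is Cohen generic over $L_{\lambda_{\min a}}$, so it avoids this set.
\end{proof}

The conditions of $\Code(w)$ are the pairs $(\sigma,E)\in\omega^{<\omega}\times[\omega_1]^{<\omega}$. We put $(\sigma',E')\le(\sigma,E)$ if $\sigma'\supseteq\sigma$, $E'\supseteq E$, and $\sigma'(k)\ne c_\alpha(w\res k)$ whenever $\alpha\in E$ and $|\sigma|\le k<|\sigma'|$. Dropping the last clause gives a version $\Code(*)$ of Cohen forcing.

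A \emph{coding iteration} is a finite support iteration of length less than $\omega_2$ in which each iterand is trivial or is the restriction of some $\Code(\dot w_i)$ below a condition, where $\dot w_i$ names a word or $*$. A condition $p$ is \emph{determined} if for each $i\in\dom p$ the value $p(i)$ is an actual pair $(\sigma,E)$, and $p\res i$ forces that the iterand is nontrivial, decides whether $\dot w_i=*$, and if not decides $\dot w_i\res|\sigma|$. By induction on the length, the determined conditions all of whose stems exceed a given length are dense. The iterands are $\sigma$-centered. So a coding iteration is ccc, has a dense subset of size at most $\aleph_1$, and preserves $\CH$.

\begin{lemma}\label{lem:exact}
In an extension of $L$ by a coding iteration, $\Phi_3(w)$ holds if and only if $w$ is the word of some iterand.
\end{lemma}
\begin{proof}
The generic real of $\Code(w)$ witnesses $\Phi_3(w)$. For the converse work in $L$. Suppose that $p$ forces that $\dot r$ witnesses $\Phi_3(\dot w)$ and that $\dot w$ differs from all $\dot w_i$. For $\alpha<\omega_1$ choose $k_\alpha$ and a determined $p_\alpha\le p$ forcing $\dot r(k)\ne c_\alpha(\dot w\res k)$ for all $k\ge k_\alpha$. Write $p_\alpha(i)=(\sigma^\alpha_i,E^\alpha_i)$ and $a_\alpha=\{\alpha\}\cup\bigcup_iE^\alpha_i$.

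Pass to an uncountable $I\subseteq\omega_1$ on which $k_\alpha$ is constant, the domains of the $p_\alpha$ form a $\Delta$-system with root $D$, and the $a_\alpha$ form a $\Delta$-system with a root $a$ disjoint from $I$. We may assume that, for $i\in D$, the following do not depend on $\alpha\in I$: the stem $\sigma^\alpha_i$, the set $E^\alpha_i\cap a$, the size of $a_\alpha\setminus a$, and the positions in $a_\alpha\setminus a$ of $\alpha$ and of the elements of $E^\alpha_i\setminus a$. Put $z_\alpha=(c_\beta)_{\beta\in a_\alpha\setminus a}$. By Lemma~\ref{lem:luzin} there are $K\ge k_\alpha$ and a tuple $e$ of functions on $2^{<K}$ such that every finite extension of $e$ is extended by $z_\alpha$ for infinitely many $\alpha\in I$.

Fix $\gamma\in I$ with $e\subseteq z_\gamma$, and let $D'$ be the set of $i\in D$ at which $p_\gamma$ forces $\dot w_i\ne*$. Choose $k\ge K$ and a determined $q\le p_\gamma$ which decides $\dot w\res k=v$ and $\dot r(k)=j$, forces $\dot w_i\res k\ne v$ for $i\in D'$, and has stems longer than $k$. Write $q(i)=(\sigma_i,E_i)$, and let $v_i$ be the value decided for $\dot w_i\res|\sigma_i|$. Extend $e$ to a finite $e'$ with two properties. The function in the position of $\alpha$ takes the value $j$ at $v$. Every function of $e'$ takes a value other than $\sigma_i(l)$ at $v_i\res l$, for $i\in D'$ and $K\le l<|\sigma_i|$. This is possible since $v$ is not an initial segment of any $v_i$.

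Take $\alpha\in I$ with $e'\subseteq z_\alpha$ and $\dom p_\alpha\cap\dom q=D$. For $i\in D'$, $\beta\in E^\alpha_i$ and $|\sigma^\alpha_i|\le l<|\sigma_i|$ we have $\sigma_i(l)\ne c_\beta(v_i\res l)$. If $\beta\in a$ or $l<K$ this follows from $q\le p_\gamma$, and otherwise from the choice of $e'$. Replace $q(i)$ by $(\sigma_i,E_i\cup E^\alpha_i)$ for $i\in D$, and add the other coordinates of $p_\alpha$. By induction along the iteration, the result extends $q$ and $p_\alpha$. It forces $\dot r(k)=j=c_\alpha(\dot w\res k)$, a contradiction.
\end{proof}

\subsection{Models}

We work in a $\Col(\omega,\omega_2)$-generic extension $\Omega$ of $L$, and ``definable'' means definable in $\Omega$. Write $M\ext N$ if $N$ is an extension of $M$ by a coding iteration of $M$. This relation is transitive. A \emph{model} is an $M\subseteq\Omega$ with $L\ext M$. When a model has to be a set, we represent it by its $H(\omega_2)$. Generic filters for coding iterations over models exist in $\Omega$. We use three standard facts.

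\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F:def} $\Omega$ is a $\Col(\omega,\omega_2)$-generic extension of every model $M$ \cite[Corollary~26.10]{Jech}. By homogeneity, a subset of an element of $M$ which is definable from parameters in $M$ belongs to $M$. Suppose that $M\ext N$, $a\in N$, and $(a,N)$ has a property definable from parameters in $M$. Restricting below a condition, we get a coding iteration of $M$ and a name $\dot a$ such that $(\dot a^G,M[G])$ has this property for every generic $G\in\Omega$.

\item\label{F:prod} If $M\ext N$, then a coding iteration of $M$ is one of $N$, with the same determined conditions and the same order. A finite support product of at most $\aleph_1$ coding iterations is therefore a coding iteration, with the factors taken in any order. Mutually generic extensions of $M$ intersect in $M$ \cite{Sol}.

\item\label{F:rec} Suppose that we have to choose models $M_i$ and objects $a_i\in M_i$ for $i<\omega_1$, subject to conditions which are definable from the earlier choices and from parameters in a model $M$. We require $N_i\ext M_i$, where $N_0=M$, $N_{i+1}=M_i$, and $N_i$ is the extension by the direct limit of the earlier iterations for limit $i$. If a choice is always possible in $\Omega$, then one coding iteration of $M$ makes all the choices, by \ref{F:def}, the ccc and the maximum principle. We call this a \emph{recursion over $M$}. For $0<i\le\omega_1$, the model $N_i$ contains $(a_j)_{j<i}$, and a word which satisfies $\Phi_3$ in $N_i$ does so in some $M_j$, $j<i$. Every real of $N_{\omega_1}$ lies in some $M_i$.
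\end{enumerate}

\section{Systems}\label{sec:systems}

Let $\Sy$ be a definable preordered set of \emph{stages}. Each stage $s$ belongs to an associated model $M_s$, and $s\le t$ implies $M_s\ext M_t$.

\begin{defn}
A \emph{diagram} consists of a model $N$ and a set $\Delta\subseteq\Sy$ of size at most $\aleph_1$ in $N$, with $M_s\ext N$ for $s\in\Delta$, such that any $s,t\in\Delta$ have a \emph{meet}: some $u\in\Delta$ with $u\le s,t$ and $M_u=M_s\cap M_t$. It is \emph{clean} if every word which satisfies $\Phi_3$ in $N$ does so in some $M_s$. A \emph{bound} is a stage $t$ above all members of $\Delta$ with $N\ext M_t$.
\end{defn}

We usually suppress $N$. For $\Delta=\{s\}$ it is $M_s$, unless we ask for a Cohen real, in which case it is a Cohen extension of $M_s$. These diagrams are clean, and so are increasing chains built by recursion.

Suppose that $s\le t$ and that some $t'\ge s$ has a property definable from parameters in $M_s$. By \ref{F:def} and \ref{F:prod} we can choose $t'$ so that $M_t\cap M_{t'}=M_s$ and $\{s,t,t'\}$ is a clean diagram, a \emph{fork}. Likewise, $\aleph_1$ such properties, listed in $M_s$, can be realized by mutually generic stages above $s$. Together with $s$ these form a clean diagram, a \emph{fan}.

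Now fix $n\ge3$, a $\Sigma^1_n$ formula $\Phi$, and a set of $\Pi^1_n$ formulas whose instances with real parameters are called \emph{requirements}. A word is \emph{coded} in $s$ if it satisfies $\Phi$ in $M_s$. Let $C(s)$ be the set of these words, and $C(\Delta)=\bigcup_{s\in\Delta}C(s)$. For a set $X\in N$ of words from the models of the members, an \emph{$X$-bound} is a bound $t$ with $C(t)=C(\Delta)\cup X$. A $\varnothing$-bound is \emph{pure}.

Assume also that each stage $s$ definably specifies a set of reals in $M_s$, its \emph{locks}, and declares some of them \emph{live}. Each lock $\ell$ has a requirement $\theta_\ell$ and a set $\pred(\ell)$ of locks. A stage \emph{keeps} a set of locks if they are all live in it. It \emph{supports} $\ell$ if it keeps $\pred(\ell)$ and its model satisfies $\theta_\ell$. Let $\Lv(\Delta)$ consist of the locks of members of $\Delta$ which are live in every member whose model contains them. A set $T\subseteq\Lv(\Delta)$ in $N$ is \emph{$X$-safe} if it has a wellorder such that, for each $\ell\in T$, every $X$-bound which keeps the elements of $T$ before $\ell$ supports $\ell$. \emph{Safe} means $\varnothing$-safe.

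\begin{defn}
These data, definable from parameters in $L$, form an \emph{$n$-system} if the following hold.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S:abs} If $s\le t$, then $\Sigma^1_{n-1}$ statements over $M_s$ are absolute between $M_s$ and $M_t$. The locks of $t$ in $M_s$ are the locks of $s$, with the same $\theta_\ell$ and $\pred(\ell)$, and those which are live in $t$ are live in $s$.
\item\label{S:bound} If $\Delta$ is clean and $T$ is $X$-safe, then there is an $X$-bound which keeps $T$.
\item\label{S:lock} Let $T$ be safe for $\{s\}$, and let $\theta$ be a requirement over $M_s$ which holds in every pure bound keeping $T$. Then some such bound has a live lock $\ell\notin M_s$ with $\theta_\ell=\theta$ and $\pred(\ell)\subseteq T$.
\item\label{S:union} If $\Delta$ is an increasing $\omega_1$-chain and every real of $N$ lies in the model of a member, then there is a bound with model $N$ which keeps $\Lv(\Delta)$.
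\end{enumerate}
\end{defn}

By \ref{S:abs}, $\Sigma^1_n$ statements persist upwards, and the bound in \ref{S:union} is pure. The models themselves, ordered by $\ext$, with $\Phi_3$ and without locks or requirements, form a $3$-system. Here \ref{S:abs} is Shoenfield's theorem. For \ref{S:bound}, force over $N$ with $\Code(w)$ for all $w\in X$ and apply Lemma~\ref{lem:exact}.

\begin{defn}
A system $\Sy'$ \emph{refines} $\Sy$ if there are a definable order preserving map $a\mapsto\bar a$ from $\Sy'$ to $\Sy$ with $M_{\bar a}=M_a$, and definable sets $P(a)$ of live locks of $\bar a$, increasing with $a$, such that the following hold. Here $\Delta$ is any diagram in $\Sy'$, $\bar\Delta$ is its image with the same $N$, and $P(\Delta)=\bigcup_{a\in\Delta}P(a)$.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R:safe} $P(\Delta)$ is safe for $\bar\Delta$.
\item\label{R:lift} If $t$ is a pure bound of $\bar\Delta$ which keeps $P(\Delta)$, and $T$ is $X$-safe for $\Delta$, then $\Delta$ has an $X$-bound $a$ which keeps $T$ and satisfies $t\le\bar a$.
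\item\label{R:req} Every requirement of $\Sy$ which is true in $M_a$ is $\theta_\ell$ for some $\ell\in P(a)$.
\end{enumerate}
\end{defn}

Note that \ref{R:safe}, \ref{R:lift} and \ref{S:bound} for $\Sy$ imply \ref{S:bound} for $\Sy'$.

\section{Separation and $\Sigma$-uniformization}\label{sec:sep}

A stage $a$ of an $(n+1)$-system is \emph{inert} if every $\Pi^1_{n+1}$ statement true in $M_a$ holds in all pure bounds of $\{a\}$.

\begin{prop}\label{prop:sep}
For each of the types $\tS,\tsep,\tboth,\tnone$, every $n$-system is refined by an $(n+1)$-system whose stages $a$ have the following property. Only in the type $\tboth$ does it have locks or requirements.
\begin{itemize}
\item[$\tS$:] $M_a\models\Unif(\Sigma^1_n)$.
\item[$\tsep$:] $M_a\models\forall z\,\Sep(\Sigma^1_n(z))$. If $a$ is inert, then $\Sep(\bP n)$ fails in $M_a$.
\item[$\tboth$:] If every requirement true in $M_a$ is $\theta_\ell$ for a live lock $\ell$ of $a$, then $\Sep(\bS n)$ and $\Sep(\bP n)$ hold in $M_a$.
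\item[$\tnone$:] If $a$ is inert, then $\Sep(\bS n)$ and $\Sep(\bP n)$ fail in $M_a$.
\end{itemize}
\end{prop}

Fix a type and an $n$-system $\Sy$ with formula $\Phi$. A \emph{pair} $p=\pa{e,z}$ codes two $\Sigma^1_n(z)$ sets $A^p_0,A^p_1$. We use \emph{link words} $\pa{1,w,u}$, \emph{cover words} $\pa{2,x,i}$ with $i<2$, and words $\pa{0,d,x,y}$ with \emph{index} $d$, \emph{input} $x$ and \emph{value} $y$. For a set $B$ of indices, $s\le_Bt$ means that $s\le t$ and that every word in $M_s\cap C(t)$ with index in $B$ belongs to $C(s)$.

\subsection{Rules and regimes}

Rules and regimes are defined by simultaneous recursion. A regime is a triple $R=(s,B,H)\in M_s$, where $s\in\Sy$, $B$ is a set of indices and $H$ is a set of rules. An \emph{$R$-stage} is a stage $t\ge_Bs$ which obeys all rules in $H$. In the type $\tsep$ it must also satisfy the \emph{finiteness condition}: for each pair $p$, only finitely many of the indices $\pa{p,k}$, $k\in\omega$, occur in coded words. A statement is \emph{$R$-possible} at an $R$-stage $t$ if it holds in the model of some $R$-stage $t'\ge_Bt$.

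Each rule has a \emph{subject}, which is a word, a lock or an index. These three are regarded as different kinds of objects. The rules are the following.

\begin{itemize}
\item A \emph{ban} of a link word or a cover word. In the type $\tnone$ a word with index $0$ may also be banned, and in the type $\tsep$ an index $\pa{p,k}$. A ban is obeyed if the word, or every word with that index, is not coded.
\item A \emph{protection} $(\ell,R')$, where $R'$ is a regime and $\ell$ is a lock of its stage which every $R'$-stage supports. It is obeyed if $\ell$ is live.
\item A \emph{selector} $(d,A)$, where $A$ is a $\bS n$ relation given by a code. It \emph{permits} $\pa{0,d,x,y}$ at $t$ if $M_t\models A(x,y)$.
\item A \emph{separator} $(d,p,R')$, where $A^p_0\cap A^p_1=\varnothing$ in every $R'$-stage. It permits words with index $d$ only at $R'$-stages $t$, and only with the values $0$ and $1$. In the type $\tboth$ it permits the value $i$ for $x$ if ``$x\in A^p_{1-i}$'' is not $R'$-possible at $t$. In the type $\tsep$ it permits the value $1$ if ``$x\in A^p_1$'' is $R'$-possible at $t$, and the value $0$ otherwise.
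\end{itemize}
The index of a selector or separator is called \emph{ruled}. Such a rule is obeyed by $t$ if all coded words with its index are permitted at $t$ and no input has two coded values. We say that $R'$ is \emph{stored} in a protection or separator.

Write $(s',B',H')\preceq(s,B,H)$ if $s'\le_{B'}s$, $B'\subseteq B$ and $H'\subseteq H$. For $R=(s,B,H)$ to be a \emph{regime} we demand that $s$ is an $R$-stage, that different rules have different subjects, that $\pa{2,x,0}$ and $\pa{2,x,1}$ are never both banned, and that $R'\preceq R$ for every stored $R'$. The type imposes the following further conditions.
\begin{itemize}
\item[$\tS$:] The only ruled index is $0$. It has the selector for a fixed lightface $\Sigma^1_n$ relation $A(x,y)$ which is universal, with the code and the parameter included in $x$.
\item[$\tnone$:] The only ruled index is $0$. It has the selector for the relation $y<2$.
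\item[$\tsep$:] There are no selectors, and a separator for $p$ has an index $\pa{p,k}$.
\item[$\tboth$:] Each selector belongs to a pair $p$, its relation being $y<2\wedge x\in A^p_y$. The set $B$ consists of ruled indices.
\end{itemize}
In the first three types $B=\varnothing$.

The rank of a rule is that of its stored regime, or $0$ if it stores none. The rank of $H$, and of $R$, is the strict supremum of the ranks of its rules. A regime has at most $\aleph_1$ rules in its model and contains the rules of its stored regimes. So its rank is below $\omega_2$, and the regimes form a definable set.

\begin{lemma}\label{lem:obey}
Let $\Delta$ be a diagram in $\Sy$, let $C=C(\Delta)\cup X$, and let $B,H\in N$ be a set of indices and a set of rules. Assume:
\begin{enumerate}[label=\textup{(\alph*)}]
\item each $(s',B',H')$ stored in $H$ has $B'\subseteq B$, $H'\subseteq H$, and $s'\le_{B'}s$ for some $s\in\Delta$;
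\item for $s\in\Delta$, each word in $C\cap M_s$ with index in $B$ belongs to $C(s)$;
\item $C$ respects the bans; in the type $\tsep$ it satisfies the finiteness condition, and in the other types it has at most one value for each ruled index and input;
\item each word of $C$ with a ruled index is permitted at some member of $\Delta$;
\item the protected locks belong to $\Lv(\Delta)$.
\end{enumerate}
Then the protected locks are $X$-safe, and every $X$-bound which keeps them obeys $H$.

Moreover, in the type $\tsep$, if $s\le t$ are $R$-stages, then a $\Sigma^1_n$ statement over $M_s$ is $R$-possible at $s$ if and only if it is $R$-possible at $t$.
\end{lemma}
\begin{proof}
We prove both parts by induction on the rank of $H$, respectively of $R$. Let $t$ be an $X$-bound. By (b), $s\le_Bt$ for all $s\in\Delta$. We show by induction on $\rho$ that if $t$ keeps the locks protected by rules of rank below $\rho$, then it obeys all rules of rank below $\rho$. By (a) and (c), it is then an $R'$-stage for every stored $R'$ of rank at most $\rho$.

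Bans are obeyed by (c). By (d), it remains to see that a word which is permitted at $s\in\Delta$ is permitted at $t$. For a selector this is upward persistence. For a separator which stores $R'$, the inner induction shows that $t$ is an $R'$-stage. In the type $\tboth$, what is not $R'$-possible at $s$ is not $R'$-possible at $t$. In the type $\tsep$ we use the second part of the lemma for $R'$; there only one value is permitted at $t$ for each input.

Now order the protected locks by the ranks of their rules. If $t$ keeps those before $\ell$, then it is a stage of the regime stored with $\ell$, so it supports $\ell$. This proves safety.

For the second part, let $t'\ge s$ be an $R$-stage in which the statement holds, chosen so that $\{s,t,t'\}$ is a fork. The fork satisfies (a)--(e) for the rules of $R$. By \ref{S:bound} it has a pure bound which is an $R$-stage, and the statement holds there. The converse is trivial.
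\end{proof}

\begin{lemma}\label{lem:moves}
Let $t$ be an $R$-stage, where $R=(s,B,H)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is an $R$-stage $t'\ge t$ with $C(t')=C(t)$ whose model contains a Cohen real over $M_t$.
\item Let $w\in M_t$ be a word which is not banned. Suppose that $w$ is a link word or a cover word, or that $w$ has a ruled index outside $B$, is permitted at $t$, and has an input without coded value. Then $\Phi(w)$ is $R$-possible at $t$.
\item Let the type be $\tsep$, $\tboth$ or $\tnone$. In the last two cases assume that, for each ruled index outside $B$, every input in $M_t$ has a coded value or has both values banned. Then any two $\Sigma^1_n$ statements over $M_t$ which are $R$-possible at $t$ are jointly $R$-possible at $t$.
\item In the type $\tsep$, if each pair in $M_t$ has almost all its indices banned, then \textup{(iii)} holds for any family of statements in $M_t$.
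\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:obey} and \ref{S:bound} to $\{t\}$, to a fork over $t$, or to a fan over $t$. Only (b) and (c) for forks and fans need comment. A real which lies in two branches lies in $M_t$, and this gives (b). Suppose that two branches code different values for the same index and input. Then both words lie in $M_t$. If the index is in $B$, both are coded in $t$. Otherwise one of them is coded in $t$, or both are banned. Each case is impossible. In a fan, a pair outside $M_t$ lies in at most one branch, so the finiteness condition holds.
\end{proof}

\subsection{Closed regimes}

A ruled index is \emph{total} at a stage if every input in its model has a coded value. In the type $\tsep$, a pair is \emph{treated} if almost all its indices are banned, and it has a separator or its two sets intersect in the current model.

\begin{defn}
A regime $R=(s,B,H)$ is \emph{closed} if the following hold.
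\begin{enumerate}[label=\textup{(E\arabic*)}]
\item\label{E:ec} Every $\Sigma^1_n$ statement over $M_s$ which is $R$-possible at $s$ holds in $M_s$.
\item\label{E:req} Every requirement of $\Sy$ which is true in $M_s$ is $\theta_\ell$ for a protected lock $\ell$.
\item\label{E:type} In the type $\tsep$, every pair in $M_s$ is treated. In the type $\tboth$, every ruled index outside $B$ is total.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:close}
Let $R=(s,B,H)$ be a regime. In the type $\tsep$ assume that each pair is treated or has no rule on its indices. Then there is $R^*\succeq R$ with the same $B$ which satisfies \ref{E:ec}, \ref{E:req} and, in the type $\tsep$, \ref{E:type}. The subjects of its new rules are locks outside $M_s$ or indices of pairs which are not treated in $R$.
\end{lemma}
\begin{proof}
We build a $\preceq$-increasing $\omega_1$-chain by recursion over $M_s$. By the usual bookkeeping, every $\Sigma^1_n$ statement and every requirement over one of its models is considered at some later step. Let $R'$ be the current regime, and $s'$ its stage.

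If a $\Sigma^1_n$ statement is considered and is $R'$-possible, move to an $R'$-stage in which it holds. If a requirement $\theta$ is considered and fails in some $R'$-stage, move to such a stage. Otherwise, by Lemma~\ref{lem:obey}, the protected locks form a safe set $T$, and $\theta$ holds in every pure bound of $\{s'\}$ which keeps $T$. Move to a stage with a new lock $\ell$ as in \ref{S:lock}. Every stage of the resulting regime $R''$ supports $\ell$, so we can add the protection $(\ell,R'')$.

In the type $\tsep$, each successor step begins by treating all untreated pairs $p\in M_{s'}$. Choose $k_p$ such that no index $\pa{p,k}$ with $k\ge k_p$ occurs in a coded word, and ban those with $k>k_p$. Then repeat the following inside $M_{s'}$ as long as possible, taking unions at limits. Pick one of these pairs $p$ which has no separator and whose sets are disjoint in all stages of the regime $R''$ obtained so far, and add the separator $(\pa{p,k_p},p,R'')$. The stage does not change and the indices are unused, so we have regimes throughout. When the process stops, a common point is possible for each remaining pair. By Lemma~\ref{lem:moves}(iv), we can move to a stage in which all of them have common points.

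At a limit take the union of the rules. The chain satisfies (a)--(e) of Lemma~\ref{lem:obey} with $X=\varnothing$; the finiteness condition holds because every pair in an earlier model has been treated. Use \ref{S:bound} at countable limits and \ref{S:union} at $\omega_1$. Every stage of the final regime $R^*$ is a stage of each earlier regime, which gives \ref{E:ec}. A requirement which is true at the end was not refuted when it was considered, which gives \ref{E:req}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sep}}

Let $\Sy'$ be the set of closed regimes. For $R=(s,B,H)$ put $\bar R=s$, and let $P(R)$ be the set of protected locks. Put $R\le R'$ if $R\preceq R'$ and no new rule of $R'$ has its subject in $M_s$. The new formula is
\[
\Phi'(w)\ \longleftrightarrow\ \exists u\,\neg\Phi(\pa{1,w,u}).
\]
By \ref{E:ec} and Lemma~\ref{lem:moves}(ii), a link word or cover word of a closed regime is uncoded if and only if it is banned. So $\Phi'(w)$ holds if and only if some $\pa{1,w,u}$ is banned.

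In the type $\tboth$, the requirements of $\Sy'$ are the statements $A^p_0\cap A^p_1=\varnothing$ and $A^p_0\cup A^p_1=\R$. The locks are the ruled indices, and those outside $B$ are live. For a selector $d$ of $p$, let $\theta_d$ be $A^p_0\cup A^p_1=\R$ and $\pred(d)=\varnothing$. For a separator $(d,p,R')$, let $\theta_d$ be $A^p_0\cap A^p_1=\varnothing$, and let $\pred(d)$ consist of the ruled indices of $R'$ outside its set $B'$.

\paragraph{The axioms.} \ref{S:abs} follows from \ref{E:ec}, and \ref{R:req} is \ref{E:req}.

Let $\Delta$ be a diagram in $\Sy'$, and let $B,H$ be the unions of the corresponding components. Passing to meets, we see that a word in the models of two members is coded in both or in neither, and that a rule in $H$ belongs to every member whose model contains its subject. If two members code values for the same ruled index and input, then by \ref{S:abs} their meet codes a value as well, so the two values agree. Hence $\bar\Delta$ satisfies (a)--(e) of Lemma~\ref{lem:obey}. This proves \ref{R:safe}, and it shows that $(t,B,H)$ is a regime for every $t$ as in \ref{R:lift}. If $\Delta$ is empty, nothing is coded in $t$, and we add the selector for $0$ when the type demands it.

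To prove \ref{R:lift}, add a Cohen real $u$ by Lemma~\ref{lem:moves}(i), and ban $\pa{1,w,u}$ for $w\in X$. In the type $\tboth$, enlarge $B$ to the set of all ruled indices outside $T$. Apply Lemma~\ref{lem:close} to obtain $R^*=(s^*,B,H^*)$. If $R^*$ is closed, it is an $X$-bound of $\Delta$ which keeps $T$. So it remains to show, in the type $\tboth$, that every $d\in T$ is total.

Suppose that $d$ is the first exception in the wellorder witnessing safety. Add $d$ and all later elements of $T$ to $B$. The resulting regime still satisfies \ref{E:ec} and \ref{E:req}, and it is now closed. It is an $X$-bound of $\Delta$ which keeps the elements of $T$ before $d$. Hence it supports $d$. Let $x\in M_{s^*}$ be an input without coded value for $d$. If $d$ has a selector, then $\theta_d$ says that some value is permitted for $x$. If $d$ has a separator $(d,p,R')$, then the indices in $\pred(d)$ are total. By Lemma~\ref{lem:moves}(iii), ``$x\in A^p_0$'' and ``$x\in A^p_1$'' are not both $R'$-possible at $s^*$, so again some value is permitted. By Lemma~\ref{lem:moves}(ii) and \ref{E:ec} for $R^*$, this value is coded, a contradiction.

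For \ref{S:lock}, let $\Delta=\{R\}$, and let $T$ and a requirement $\theta$ about $p$ be given. We repeat the construction with $X=\varnothing$. Just before applying Lemma~\ref{lem:close}, we put a rule on the new index $u$. If $\theta$ is $A^p_0\cup A^p_1=\R$, this is the selector for $p$. Otherwise it is a separator for $p$ which stores the current regime, so that $\pred(u)=T$. This is a legitimate separator: $\theta$ holds in some pure bound of $\{R\}$, hence in the model of $R$, hence by \ref{E:ec} in all $R$-stages. Place $u$ after all elements of $T$. By the hypothesis of \ref{S:lock}, the preceding paragraph applies to $u$ as well.

For \ref{S:union}, take $t$ from \ref{S:union} for $\Sy$ and form $(t,B,H)$. Each instance of \ref{E:ec}--\ref{E:type} has its parameters in a member of the chain and is inherited from that member.

\paragraph{The positive properties.} Let $R=(s,B,H)$ be closed. In the type $\tS$, by \ref{E:ec} and Lemma~\ref{lem:moves}(ii), every $x$ with nonempty section has a coded value. So $\Phi(\pa{0,0,x,y})$ uniformizes the universal relation.

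For a ruled index $d$ let $D^d_i=\{x:\Phi(\pa{0,d,x,i})\}$. If $d$ is total, these two $\Sigma^1_n(d)$ sets partition $\R$. In the type $\tsep$, a disjoint pair $p=\pa{e,z}$ has a separator $(d,p,R')$ with $d$ recursive in $z$, and $d$ is total by \ref{E:ec} and Lemma~\ref{lem:moves}(ii). If $x\in A^p_1$, the permitted value is $1$. If $x\in A^p_0$, then ``$x\in A^p_1$'' is not $R'$-possible, as the sets are disjoint in all $R'$-stages, so the value is $0$. Thus $D^d_0$ is a $\Delta^1_n(z)$ separating set.

In the type $\tboth$, a live separator for $p$ gives $D^d_i\cap A^p_{1-i}=\varnothing$, so it separates $A^p_0$ from $A^p_1$. A live selector for $p$ gives $D^d_i\subseteq A^p_i$, so it separates their complements.

\paragraph{The negative properties.} Let the type be $\tsep$ or $\tnone$, and let $R=(s,\varnothing,H)$ be closed and inert. Let $A_0,A_1$ be $\bS n$ sets which partition the reals of $M_s$. By Lemma~\ref{lem:moves}(i), take an $R$-stage $t$ with $C(t)=C(s)$ and a real $x\in M_t\setminus M_s$. Let $R_t$ be the regime $(t,\varnothing,H)$, with bans added in the type $\tnone$ for all words with index $0$ in $M_t\setminus M_s$. Then Lemma~\ref{lem:moves}(iii) applies to $R_t$ at $t$; for inputs in $M_s$ use \ref{E:ec} and Lemma~\ref{lem:moves}(ii).

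The sets $E_i=\{y:\Phi(\pa{2,y,i})\}$ cover the reals of $M_s$. Suppose that $A_i\subseteq E_i$ for both $i$. For each $i$, add the ban of $\pa{2,x,1-i}$ to $R_t$ and apply Lemma~\ref{lem:close}. This yields a pure bound of $\{R\}$. As $R$ is inert, $A_0\cup A_1=\R$ and $A_{1-i}\subseteq E_{1-i}$ still hold there, so $x\in A_i$ holds there. Thus ``$x\in A_0$'' and ``$x\in A_1$'' are both $R_t$-possible at $t$, hence jointly so. By \ref{E:ec}, $A_0$ and $A_1$ intersect in $M_s$, a contradiction. So the complements of $E_0$ and $E_1$ witness the failure of $\Sep(\bP n)$.

In the type $\tnone$, suppose that $D^0_i\subseteq A_i$ for both $i$. Lemma~\ref{lem:close}, applied to $R_t$, gives a pure bound of $\{R\}$ in which $x$ has no coded value. There $x\in A_i$ for some $i$, as $R$ is inert. The word $\pa{0,0,x,1-i}$ is not banned in $R$. By Lemma~\ref{lem:moves}(ii), $A_i\cap D^0_{1-i}\ne\varnothing$ is $R$-possible at $s$. So it holds in $M_s$, a contradiction. Hence $D^0_0$ and $D^0_1$ witness the failure of $\Sep(\bS n)$.\qed

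\section{$\Pi$-uniformization}\label{sec:up}

\begin{prop}\label{prop:up}
Every $n$-system is refined by an $(n+2)$-system, without locks or requirements, all of whose models satisfy $\Unif(\Pi^1_n)$.
\end{prop}

Fix an $n$-system $\Sy$ with formula $\Phi$, and a lightface universal $\Pi^1_n$ relation $A(x,y)$, with the code and the parameter included in $x$. We use \emph{value words} $\pa{0,x,y}$ with \emph{key} $\pa{0,x}$, and \emph{link words} $\pa{1,p,u}$ with key $\pa{1,p}$. A lock is its own key. For each $x$ with nonempty section, exactly one value word will stay uncoded. Its value is either \emph{selected} from the present reals by a choice function, or added later and \emph{marked}.

\subsection{Levels}

A \emph{marked stage} is a triple $a=(s,\chi,F)\in M_s$. Here $s\in\Sy$, $\chi$ is a choice function on the nonempty sets of reals of $M_s$, and $F$ assigns a \emph{phase} $\xi<\omega_2$ to certain value words, link words and locks. These are the \emph{marks} of $a$, and they must have distinct keys. We write $M_a$ and $C(a)$ for $M_s$ and $C(s)$.

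Let $\Theta$ be a cardinal of $\Omega$ larger than the number of marked stages. A mark of phase $\xi$ has the \emph{time} $\Theta\cdot\xi$. Let $a\res\alpha$ be $a$ without the marks of time at least $\alpha$.

By recursion on $\alpha<\Theta\cdot\omega_2$ we define a set $K_\alpha$ of marked stages with marks of time below $\alpha$, a relation $\le_\alpha$ on it, and the words \emph{selected at level $\alpha$}. An element of $K_\alpha$ is understood to carry its \emph{level} $\alpha$. A level $\delta$ is \emph{stable} if it is not a multiple of $\Theta$, nothing is selected at level $\delta$ for any element of $K_\delta$, and $\le_{\delta+1}$ equals $\le_\delta$. For $a\in K_\alpha$ we use the following terms.
\begin{itemize}
\item An \emph{extension} of $a$ is any $b\ge_\alpha a$. A $\Pi^1_n$ statement over $M_a$ is \emph{certified} at $a$ if it holds in the models of all extensions. Let $Y(a,x)$ be the set of $y\in M_a$ for which $A(x,y)$ is certified. It belongs to $M_a$ by \ref{F:def}.
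\item A word is \emph{forbidden} at $a$ if it is a mark or was selected at a level below $\alpha$. A real $x$ is \emph{open} if no word with key $\pa{0,x}$ is forbidden.
\item We write $c\sqsubseteq a$ if $c\le_\alpha a$, or if $c$ has a stable level $\delta<\alpha$, $c\le_\delta a\res\delta$, and no mark of $a$ of time at least $\delta$ belongs to $M_c$.
\item A word or lock $m$ is \emph{independent} in $a$ if every word in $C(a)$ lies in $M_c$ for some $c\sqsubseteq a$ with $m\notin M_c$. In particular $m\notin C(a)$.
\item A real $x\in M_a$ is \emph{free} at $a$ if there are an extension $b$ and $y\in Y(b,x)\setminus M_a$ such that $\pa{0,x,y}$ is independent in $b$.
\end{itemize}

The set $K_0$ consists of the marked stages without marks, and $\le_0$ means extension of the stage and of the choice function. For limit $\alpha$, we have $a\in K_\alpha$ or $a\le_\alpha b$ if this holds for the restrictions to every $\beta<\alpha$.

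For the successor step, let the marks of $a$ have time at most $\beta$, and let $a^-=a\res\beta\in K_\beta$. Suppose that $x$ is open and not free at $a^-$, that $Y(a^-,x)\ne\varnothing$, and that $a$ has no mark with key $\pa{0,x}$. Then $\pa{0,x,\chi(Y(a^-,x))}$ is \emph{selected at level $\beta$}. We put $a\in K_{\beta+1}$ if:
\begin{enumerate}[label=\textup{(K\arabic*)}]
\item\label{K:unc} no marked or selected word is coded, and the marked locks are live;
\item\label{K:just} if $\pa{0,x,y}$ is a mark of time $\beta$, then $x$ is open at $a^-$ and $y\in Y(a^-,x)$; if a lock is a mark of time $\beta$, then every extension of $a^-$ supports it.
\end{enumerate}
For $a,b\in K_{\beta+1}$ we put $a\le_{\beta+1}b$ if $a^-\le_\beta b^-$ and:
\begin{enumerate}[label=\textup{(K\arabic*)},start=3]
\item\label{K:marks} $a$ and $b$ have the same marks of time $\beta$ with key in $M_a$;
\item\label{K:Y} $Y(a^-,x)=Y(b^-,x)$ for every $x\in M_a$ which is open and not free at $a^-$.
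\end{enumerate}

A statement certified at $a\res\beta$ is certified at $a$, since extensions restrict to extensions. Between two consecutive multiples of $\Theta$, the sets $K_\alpha$ and the relations $\le_\alpha$ decrease, and each marked stage selects at most once for each $x$. By the choice of $\Theta$, every such interval contains stable levels. So any $\aleph_1$ levels which are listed in a model have a stable upper bound. If $a$ has a stable level, then by the definition of stability and \ref{K:Y},
\begin{equation}\label{eq:stable}
x\text{ is open at }a\text{ and }Y(b,x)\ne\varnothing\text{ for some extension }b\ \Longrightarrow\ x\text{ is free at }a .
\end{equation}

\subsection{Products and invariance}

An \emph{$\alpha$-diagram} is a diagram with respect to $\sqsubseteq$ whose members have level $\alpha$ or a stable level below $\alpha$, and in which any two members have a meet whose level is the smaller of their levels. Safety and $X$-bounds refer to the underlying diagram in $\Sy$.

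\begin{lemma}\label{lem:main}
The following hold for every $\alpha<\Theta\cdot\omega_2$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The relation $\sqsubseteq$ is transitive up to level $\alpha$. If $c\sqsubseteq e\in K_\alpha$, then a word in $M_c$ is forbidden at $c$ if and only if it is forbidden at $e$. If $x\in M_c$ is open at $e$, it is open at $c$; the converse holds if $c$ has level $\alpha$.
\item Let $\Delta$ be an $\alpha$-diagram. Let $X\in N$ consist of words each of which lies in the model of some member where it is not forbidden. Then the locks marked in $\Delta$ are $X$-safe. Let $t$ be an $X$-bound which keeps them. Then $t$, any choice function in $M_t$ extending those of the members, and the union of the marks form some $b\in K_\alpha$ with $a\sqsubseteq b$ for all $a\in\Delta$.
\item If $c\sqsubseteq e\in K_\alpha$, then a statement over $M_c$ is certified at $c$ if and only if it is certified at $e$. If $x\in M_c$ is free at $c$, it is free at $e$; the converse holds if $c$ has level $\alpha$.
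\item If $c\sqsubseteq e\in K_\alpha$ and the level of $c$ is stable, then no word in $M_c$ is selected at level $\alpha$ for any $e'$ with $e'\res\alpha=e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that all four statements hold below $\alpha$.

(1) Suppose that $c\le_\alpha e$. By \ref{K:marks}, \ref{K:Y}, and (1) and (3) below $\alpha$, the two stages have the same marks with key in $M_c$ and make the same selections for $x\in M_c$. If $c$ has a stable level $\delta<\alpha$, apply this at $\delta$, and use the definition of $\sqsubseteq$ together with (4) at the levels in $[\delta,\alpha)$.

Below $\alpha$, a real which is open and not free remains so in extensions. Hence \ref{K:Y}, and with it $\le_\alpha$, is transitive. Finally let $c'\sqsubseteq c\sqsubseteq e$. A mark of $e$ which lies in $M_{c'}$ is a mark of $c$, hence of $c'$. So $c'\sqsubseteq e$.

(2) The choice functions of the members agree, because a set in two of the models lies in the model of the meet. Let $m$ be a mark of $a'\in\Delta$, let $a\in\Delta$, and let $u$ be their meet. Suppose that $m\in M_a$, or that the key of $m$ is in $M_a$ and its time is below the level of $a$. In both cases $m$ is a mark of $u$, hence of $a$. It follows that the union of the marks has distinct keys, that the marked locks are in $\Lv(\Delta)$, and that \ref{K:marks} and the clause on marks in the definition of $\sqsubseteq$ hold between the members and $b$.

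For $\beta<\alpha$, cutting the members of level above $\beta$ down to level $\beta$ gives a $\beta$-diagram, to which the induction hypothesis applies. Order the marked locks by time. Let $\ell$ be a mark of $a$ of time $\beta$. An $X$-bound which keeps the earlier locks yields an extension of $a\res\beta$, so it supports $\ell$ by \ref{K:just}. This proves safety. The induction hypothesis also gives $b\res\beta\in K_\beta$ for $\beta<\alpha$, with the cut members $\sqsubseteq$-below it. This settles the cases in which $\alpha$ is zero or a limit.

Let $\alpha=\beta+1$. Write $a^-$ for the cut version of a member $a$, and $b^-=b\res\beta$. Condition \ref{K:just} passes from the members to $b$ by (1) and (3) at $\beta$.

We check \ref{K:Y} for a member $a$ of level $\alpha$. Let $x\in M_a$ be open and not free at $a^-$. By (3) at $\beta$, we have $Y(a^-,x)=Y(b^-,x)\cap M_a$. Suppose that $y\in Y(b^-,x)\setminus M_a$, and put $m=\pa{0,x,y}$. Every word in $C(b)$ lies in the model of a member. If $m$ lay in none of these models, it would be independent in $b^-$, and $x$ would be free at $a^-$. So $m\in M_{a'}$ for some $a'\in\Delta$, and $y\in Y(a'^-,x)$ by (3). Let $u$ be the meet of $a$ and $a'$. Then $x\in M_u$ and $y\notin M_u$. By (1) and (3), $x$ is open and not free at $u^-$. If $a'$ has level $\alpha$, this contradicts \ref{K:Y} for $u\le_\alpha a'$. Otherwise $u$ and $a'$ have the same stable level, and it contradicts \eqref{eq:stable}.

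It remains to check \ref{K:unc} for words. Let $m\in C(b)$. Then $m\in M_a$ for a member $a$ at which $m$ is not forbidden. So $m$ is not a mark of $b$, by the first paragraph. If $a$ has a level below $\alpha$, then $m$ is not selected for $b$ at level $\beta$, by (4). If $a$ has level $\alpha$, then $a$ and $b$ select the same words at level $\beta$ for inputs in $M_a$, by \ref{K:marks}, \ref{K:Y}, (1) and (3). So again $m$ is not selected.

(3) Let $\delta$ be the level of $c$. An extension of $e$ restricts to an extension of $c$. So whatever is certified at $c$ is certified at $e$. Now let $c'$ be an extension of $c$ which refutes a given statement, or which witnesses that $x$ is free, with the word $m=\pa{0,x,y}$. Choose $c'$ so that $\{c,e,c'\}$ is a fork. This is an $\alpha$-diagram. By (2) and \ref{S:bound} there is an extension $e'$ of $e$ with $c'\sqsubseteq e'$ and $C(e')=C(e)\cup C(c')$.

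In the first case $e'$ refutes the statement as well. In the second case $y\in Y(e',x)\setminus M_e$. The word $m$ is independent in $e'$: for words in $C(e)$ use $e$ itself, and for words in $C(c')$ use the independence in $c'$ and transitivity. So $x$ is free at $e$. If $\delta=\alpha$, a witness to freeness at $e$ is also one at $c$.

(4) Suppose that $\pa{0,x,y}\in M_c$ is selected. Then $x$ is open at $c$ by (1), and $y\in Y(c,x)$ by (3). By \eqref{eq:stable}, $x$ is free at $c$, hence at $e$. So nothing is selected for $x$.
\end{proof}

We call the stage $b$ in (2) a \emph{lift} of $t$. Applying (2) to a single stage shows that a marked stage of stable level belongs to all later $K_\alpha$, and is $\sqsubseteq$-below itself at the later level.

\begin{lemma}\label{lem:mark}
Let $b$ have a stable level $\delta$, and let $m\in M_b$ be independent in $b$, with unmarked key. If $m=\pa{0,x,y}$, assume that $x$ is open and $y\in Y(b,x)$. If $m$ is a lock, assume that it is live and supported by all extensions of $b$. Let $b'$ arise by marking $m$ at a time $\beta>\delta$. Then $b'\in K_\alpha$ for all $\alpha>\beta$, and $a\sqsubseteq b'$ whenever $a\le_\delta b$ and $m\notin M_a$.
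\end{lemma}
\begin{proof}
We show by induction on $\alpha\ge\delta$ that $b'\res\alpha\in K_\alpha$. Each coded word lies in $M_c$ for some $c\sqsubseteq b$ with $m\notin M_c$. The level of $c$ is stable and $c\sqsubseteq b'\res\alpha$. By Lemma~\ref{lem:main}(4), the word is not selected at level $\alpha$. As $m$ is not coded, \ref{K:unc} holds. By the same item with $c=b$, nothing is selected at the levels in $[\delta,\beta)$. So the hypotheses on $m$ give \ref{K:just} at $\beta$. The last assertion is the definition of $\sqsubseteq$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:up}}

For marked stages of stable levels, put $a\le b$ if $a\sqsubseteq b$ and every link key in $M_a$ which is unmarked in $a$ is unmarked in $b$. By \ref{K:marks}, this holds for all extensions $b$ of $a$. Call $a$ \emph{closed} if its level is stable and the following hold.
\begin{enumerate}[label=\textup{(C\arabic*)}]
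\item\label{C:ec} If $a\le b$, $\psi(z)$ is a $\Pi^1_n$ formula over $M_a$, and $b$ certifies $\psi(z)$ for some $z$, then $a$ certifies $\psi(z)$ for some $z$.
\item\label{C:open} $Y(a,x)=\varnothing$ for every open $x$.
\item\label{C:req} Every requirement of $\Sy$ which is true in $M_a$ is $\theta_\ell$ for a marked lock $\ell$.
\end{enumerate}
Let $\Sy'$ be the set of closed stages, ordered by $\le$. Let $\bar a$ be the underlying stage and $P(a)$ the set of marked locks. Then \ref{R:req} is \ref{C:req}.

\paragraph{Truth and uniformization.} Let $a$ be closed. If an extension $b$ refutes a $\Pi^1_n$ statement over $M_a$, then the $\Pi^1_{n-1}$ matrix of a counterexample is certified at $b$. By \ref{C:ec} there is a counterexample in $M_a$. So a $\Pi^1_n$ statement is true in $M_a$ if and only if it is certified at $a$. With Lemma~\ref{lem:main}(3) and \ref{C:ec}, this shows that $\Sigma^1_{n+1}$ statements are absolute along $\le$ in $\Sy'$, which is \ref{S:abs}.

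A word which is not forbidden can be coded in an extension, by Lemma~\ref{lem:main}(2) and \ref{S:bound}. So it is coded in $a$. If $x$ has a nonempty section in $M_a$, then $x$ is not open, by \ref{C:open}. Exactly one word $\pa{0,x,y}$ is then forbidden, since marking and selecting are only done for open $x$, and $A(x,y)$ is certified for this $y$. Therefore the $\Pi^1_n$ relation
\[
A(x,y)\wedge\neg\Phi(\pa{0,x,y})
\]
uniformizes $A$ in $M_a$. The new formula is the $\Sigma^1_{n+2}$ formula
\[
\Phi'(w)\ \longleftrightarrow\ \exists v\,\forall u\ \Phi(\pa{1,\pa{w,v},u}).
\]
It holds in $M_a$ if and only if some link key $\pa{1,\pa{w,v}}$ in $M_a$ is unmarked.

\paragraph{A common level.} Let $a\le b$ be closed. We claim that $a\le_\alpha b\res\alpha$ for every $\alpha$ from the level of $a$ on. We argue by induction on $\alpha$, and only the successor step needs proof. Let $x\in M_a$ be open at $a$. By \ref{C:open} and \ref{C:ec}, $Y(b,x)=\varnothing$, and so $Y(b\res\alpha,x)=\varnothing$. This gives \ref{K:Y}. By \ref{K:just} and Lemma~\ref{lem:main}(1), it also shows that $b$ has no mark of time $\alpha$ with key $\pa{0,x}$ for any $x\in M_a$. The same holds for link keys in $M_a$ by the definition of $\le$, and for locks in $M_a$ by that of $\sqsubseteq$. This gives \ref{K:marks} and proves the claim.

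So a diagram $\Delta$ in $\Sy'$ becomes a $\delta$-diagram when all its members are raised to one large stable level $\delta$. Now Lemma~\ref{lem:main}(2) gives \ref{R:safe}.

\paragraph{Bounds.} Let $t$ and $X$ be as in \ref{R:lift}. Lift $t$ to $K_\delta$. Then pass to a lift $a_0$ of a pure bound which contains a new Cohen real $v$. Call a link key \emph{promised} if it lies in the model of a member of $\Delta$ and is unmarked there, or if it is $\pa{1,\pa{w,v}}$ with $w\in X$. No promised key is marked in $a_0$.

By recursion over $M_{a_0}$ we build a $\sqsubseteq$-increasing $\omega_1$-chain of stages of stable levels in which no promised key is marked. At limits, the chain is an $\alpha$-diagram for any larger stable $\alpha$, and we take a lift of a pure bound. We use \ref{S:bound} at countable limits and \ref{S:union} at $\omega_1$. At successor steps, with current stage $a$, the bookkeeping presents one of the following tasks. Each task with parameters in one of the models is eventually presented.
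\begin{enumerate}[label=\textup{(T\arabic*)}]
\item A $\Pi^1_n$ formula $\psi(z)$. If some $b\sqsupseteq a$ of stable level marks no promised key and certifies $\psi(z)$ for some $z$, move to such a $b$.
\item Reals $x,y$ such that $x$ is open and $y\in Y(a,x)$. By \eqref{eq:stable}, $x$ is free. Take an extension $b$ and a word witnessing this, and mark the word by Lemma~\ref{lem:mark}.
\item A link key $\pa{1,p}$ which is neither marked nor promised. Take an extension $b$ with $C(b)=C(a)$ which contains a new Cohen real $u$. The word $\pa{1,p,u}$ is independent in $b$. Mark it.
\item A requirement $\theta$. If it is not certified, move to an extension which refutes it. If it is certified, it holds in every pure bound which keeps the marked locks, by Lemma~\ref{lem:main}(2). Take a stage with a new lock $\ell$ as in \ref{S:lock}, and lift it to an extension $b$. Then $\ell$ is independent in $b$ and supported by all extensions of $b$. Mark it.
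\end{enumerate}

Let $r$ be the final stage. By (T3), its unmarked link keys are exactly the promised ones. Hence every $b\ge r$ was available in each instance of (T1), and \ref{C:ec} follows by Lemma~\ref{lem:main}(3). Conditions \ref{C:open} and \ref{C:req} follow from (T2), (T4) and Lemma~\ref{lem:main}(1),(3). So $r$ is closed and lies above all members of $\Delta$. By the choice of the promised keys it is an $X$-bound, and $t\le\bar r$. This proves \ref{R:lift}.

Finally, let $\Delta$ be an $\omega_1$-chain as in \ref{S:union}. Lift the bound given by \ref{S:union} for $\Sy$ to a stage $b$ of large stable level. It has no further marks, so $a\le b$ for all $a\in\Delta$. Each instance of \ref{C:ec}--\ref{C:req} for $b$ is inherited from a member which contains its parameters. Axiom \ref{S:lock} is void.\qed

\section{The iteration}\label{sec:iteration}

\begin{proof}[Proof of Theorem~\ref{main:pattern}]
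Let $n_0=3$, and let $\Sy_0$ be the $3$-system of all models. Given the $n_k$-system $\Sy_k$, let $\Sy_{k+1}$ be its refinement of type $\tau(n_k)$ from Proposition~\ref{prop:sep} or~\ref{prop:up}. So $n_{k+1}=n_k+2$ if $\tau(n_k)=\tP$, and $n_{k+1}=n_k+1$ otherwise. The constructions are uniform, so the sequence of systems is definable from $\tau$. We have to find one model which belongs to all of them.

Fix in $L$ a function $i\mapsto k(i)$ from $\omega_1$ to $\omega$ which takes every value cofinally often. By recursion over $L$ we choose $a_i\in\Sy_{k(i)}$ for $i<\omega_1$. At step $i$, let $\Delta_k$ consist of the images in $\Sy_k$ of those $a_j$ with $j<i$ and $k(j)\ge k$. We maintain the following for all $k$:
\begin{equation}\label{eq:tower}
\Delta_k\text{ is increasing},\qquad C(\Delta_k)=C(\bar\Delta_{k+1}),\qquad P(\Delta_{k+1})\subseteq\Lv(\Delta_k).
\end{equation}
These conditions are preserved at limits. We regard each $\Delta_k$ as a diagram with the model $N_i$ of \ref{F:rec}. By \eqref{eq:tower}, every pure bound of $\Delta_k$ is a pure bound of $\bar\Delta_{k+1}$. So $P(\Delta_{k+1})$ is safe for $\Delta_k$, by \ref{R:safe}.

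By induction on $k$ we find a pure bound $b_k$ of $\Delta_k$ which keeps $P(\Delta_{k+1})$, with $b_k\le\bar b_{k+1}$. As $\Delta_0$ is clean, $b_0$ exists by \ref{S:bound}. Given $b_k$, apply \ref{R:lift} to $\Delta_{k+1}$ with $t=b_k$ and $T=P(\Delta_{k+2})$.

Put $a_i=b_{k(i)}$. For $k\le k(i)$, its image in $\Sy_k$ lies above $b_k$, so $\Delta_k$ stays increasing. For $k=k(i)$, the other two parts of \eqref{eq:tower} are preserved because $b_k$ is pure and keeps $P(\Delta_{k+1})$. For $k<k(i)$ they are preserved because the new top of $\Delta_k$ is the image of the new top of $\Delta_{k+1}$. For $k>k(i)$ nothing changes.

The recursion defines a coding iteration $\mathbb P\in L$. Let $V=L[G]$ for a $\mathbb P$-generic $G\in\Omega$. Each final $\Delta_k$ is an $\omega_1$-chain whose models exhaust the reals of $V$. By \ref{S:union}, $V$ is the model of some stage of $\Sy_k$, for every $k$. Fix $k$, put $n=n_k$, and let $a\in\Sy_{k+2}$ have the model $V$. Then $\bar a\in\Sy_{k+1}$ has the model $V$ as well.

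If $\tau(n)=\tP$, then $V\models\Unif(\Pi^1_n)$ by Proposition~\ref{prop:up}. By \eqref{eq:classical}, this also takes care of the skipped level $n+1$. If $\tau(n)=\tS$, we apply Proposition~\ref{prop:sep} to $\bar a$. If $\tau(n)=\tboth$, its hypothesis on $\bar a$ holds by \ref{R:req}.

If $\tau(n)$ is $\tsep$ or $\tnone$, we have to show that $\bar a$ is inert. Let $t$ be a pure bound of $\{\bar a\}$. There are no locks in $\Sy_{k+1}$, so \ref{R:lift} gives $a'\ge a$ with $t\le\bar a'$. A $\Pi^1_{n+1}$ statement true in $V$ holds in $M_{a'}$, by \ref{S:abs} for $\Sy_{k+2}$. Hence it holds in $M_t$, by \ref{S:abs} for $\Sy_{k+1}$.

Every condition of $\mathbb P$ belongs to a generic filter in $\Omega$, so $\mathbb P$ forces all these properties. It is ccc, has a dense subset of size $\aleph_1$, and preserves $\CH$.
\end{proof}

\section{Reduction and the classification}\label{sec:red}

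The last step of the next proof is the classical diagonal argument for $\Red(\Gamma)\Rightarrow\neg\Sep(\Gamma)$. The point is that this argument needs less than reduction.

\begin{proof}[Proof of Theorem~\ref{main:zfc}]
Let $U\subseteq\R^2$ be a $\Sigma^1_{n+1}$ set which is universal for $\bS{n+1}$. For $z=(z_0,z_1)\in\R^2$, which we identify with a real, let $U_i(z)\leftrightarrow U(z_i,z)$. Write $U_i(z)\leftrightarrow\exists t\,P_i(z,t)$ with $P_i\in\Pi^1_n$. Reduce the sets
\[
\{(z,t_0,t_1):P_0(z,t_0)\},\qquad\{(z,t_0,t_1):P_1(z,t_1)\}
\]
to $Q_0$ and $Q_1$, and put
\[
A_0(z)\leftrightarrow\exists t_0\forall t_1\,Q_0(z,t_0,t_1),\qquad
A_1(z)\leftrightarrow\exists t_1\forall t_0\,Q_1(z,t_0,t_1).
\]
These sets are $\bS{n+1}$, and they are lightface if the $Q_i$ are. They are disjoint, because $Q_0$ and $Q_1$ are. If $P_0(z,t_0)$ holds and $U_1(z)$ fails, then $Q_0(z,t_0,t_1)$ holds for every $t_1$. So $U_0\setminus U_1\subseteq A_0$, and likewise $U_1\setminus U_0\subseteq A_1$.

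Suppose that $C\in\bD{n+1}$ contains $A_0$ and is disjoint from $A_1$. Choose $z_0$ and $z_1$ such that the sections of $U$ at $z_0$ and $z_1$ are $\R\setminus C$ and $C$. If $z\in C$, then $z\in U_1\setminus U_0\subseteq A_1$. If $z\notin C$, then $z\in U_0\setminus U_1\subseteq A_0$. Both are impossible. The last sentence of the theorem follows from \eqref{eq:classical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:class}]
The two pairs are refuted by \eqref{eq:classical} and Theorem~\ref{main:zfc}. Suppose that $\mathcal T$ contains neither. Let $\tau(n)=\tP$ if $\Red(\bP n)\in\mathcal T$. Let $\tau(n)=\tS$ if $\mathcal T$ contains $\Red(\bS n)$ or $\Red(\bP{n-1})$. Let $\tau(n)=\tboth$ otherwise.

In the first case $\mathcal T$ contains $\Sep(\bS n)$, and in the second case it does not. So $\tau$ is well defined, and it satisfies the hypothesis of Theorem~\ref{main:pattern}. In the first case $\Sep(\bP n)\notin\mathcal T$, so the statements of $\mathcal T$ at level $n$ all follow from $\Unif(\Pi^1_n)$. In the second case they all follow from $\Unif(\Sigma^1_n)$. In the third case they are separation statements. Now apply Theorem~\ref{main:pattern}.
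\end{proof}

For separation alone there is no restriction at all, even if failures are prescribed. In particular we obtain all the models attributed to Harrington in the introduction.

\begin{cor}
Let $E,E'\in L$ be sets of integers $n\ge3$. There is a ccc extension of $L$ satisfying $\CH$ in which, for all $n\ge3$, $\Sep(\bS n)$ holds if and only if $n\in E$, and $\Sep(\bP n)$ holds if and only if $n\in E'$.
\end{cor}
\begin{proof}
Use the type $\tboth$ on $E\cap E'$, $\tsep$ on $E\setminus E'$, $\tS$ on $E'\setminus E$, and $\tnone$ elsewhere.
\end{proof}

\section{Open questions}

In the type $\tboth$, the separating sets are defined from generic indices. We do not know how to remove these parameters.

\begin{question}
Can $\Sep(\Sigma^1_n(a))$ and $\Sep(\Pi^1_n(a))$ hold together for all reals $a$, for some $n\geq3$?
\end{question}

Theorem~\ref{main:class} classifies the sets of positive statements. To prescribe arbitrary failures of reduction and uniformization as well, one would have to decide questions such as the following.

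\begin{question}
Does $\Red(\bP n)$ imply $\Red(\bS{n+1})$ in $\ZFC$?
\end{question}

Under projective determinacy uniformization comes from scales, which our construction does not provide.

\begin{question}
Can the scale property for every $\Pi^1_{2k+1}$ be forced over $L$?
\end{question}

\end{document}
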